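\documentclass[12pt]{amsart}
\usepackage[margin=3.0cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Graph}{Graph}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title[Local splitting of complex Dirac structures]{Analytic frames and the local splitting\\ of complex Dirac structures}
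\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D18; 53D17, 35N10}

\begin{abstract}
Blohmann proved that a real Dirac structure is locally a gauge transform of the pull-back of a Poisson structure. We extend this to every smooth complex Dirac structure whose anchor vector fields, together with their conjugates, generate an involutive module. No rank is assumed to be constant. The hypothesis is automatic for real Dirac structures and for generalized complex structures. It cannot be dropped, nor replaced by its pointwise version. The pull-back is taken along complex-valued functions, and we determine exactly when it is a product. The proof uses a degenerate heat flow to construct a frame whose complex vector fields can be exponentiated. As applications we obtain splitting theorems for complex Lie algebroids and for complex presymplectic forms with removable singularities.
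\end{abstract}

\maketitle

\section{Introduction}

Dirac structures \cite{Courant} interpolate between closed 2-forms and Poisson bivectors, and locally they are assembled from these two ingredients. By Blohmann's splitting theorem \cite{Blohmann}, every real Dirac structure has near a given point the form
\begin{equation}\label{eq:Blohmann}
 L = e^{B}\bigl(TS\times\Graph(\Pi)\bigr),
\end{equation}
where either the closed 2-form $B$ or the Poisson bivector $\Pi$ can be made to vanish at the point. He deduced that a closed 2-form whose graph extends over a singularity is a smooth form plus the partial inverse of a Poisson bivector. Bursztyn, Lima, and Meinrenken \cite{BLM} extended \eqref{eq:Blohmann} to neighborhoods of transversals.

These proofs integrate vector fields in the image of the anchor. For complex Dirac structures, which include generalized complex and CR structures, such vector fields need not have flows. Aguero and Rubio \cite{AR} split off real directions under constant rank assumptions, which leaves a transverse complex Dirac structure. Bailey \cite{Bailey} had identified the transverse factor of a generalized complex structure as a holomorphic Poisson structure by a Nash--Moser argument.

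The following example shows what is at stake. For a real function $b(t,x)$ consider the closed 2-form
\begin{equation}\label{eq:example}
 \omega_b = d\Bigl(\frac{dx-\ii b\,dt}{y}\Bigr)
\end{equation}
on $\R^3\setminus\{y=0\}$. Its graph always extends to a complex Dirac structure on $\R^3$. For $b=x$ we have $\omega_b=(Z^2)^{-2}dZ^1\wedge dZ^2$ with $Z=(xe^{-\ii t},ye^{-\ii t})$. So $\omega_b$ is the inverse of a Poisson structure in two complex-valued functions, although these are not part of a product chart. We will see that such a splitting exists for every smooth $b=b(x)$, but not for every smooth $b=b(t,x)$.

\subsection{Main results}

Let $L$ be a complex Dirac structure with anchor $\rho$, and let $\cF=\rho(\Gamma(L))$. We call $L$ \emph{Levi-flat} if the module $\cF+\overline{\cF}$ is closed under the Lie bracket. Theorem~\ref{thm:splitting} states that near every point a Levi-flat $L$ has the form
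\[
 L=e^B\Graph_Z(\Pi).
\]
Here $Z^1,\dots,Z^q$ are complex functions with independent differentials, $\Pi^{ab}=\{Z^a,Z^b\}$ is a Poisson structure in these functions, and $\Graph_Z(\Pi)$ is its pull-back. As in \eqref{eq:Blohmann}, either $B$ or $\Pi$ can be made to vanish at the point. In the second case all directions of the anchor, real or not, have been split off.

Theorem~\ref{thm:product} gives a necessary and sufficient condition, for an arbitrary complex Dirac structure, for the second splitting to hold with $Z$ part of a chart. It contains the real splitting theorem and, up to complex gauge transformations, Bailey's theorem. Theorem~\ref{thm:algebroid} is a version for Lie algebroids, and Theorem~\ref{thm:omega} describes removable singularities of complex presymplectic forms.

One would like to have the splitting with no hypothesis at all. Proposition~\ref{prop:counter} shows that this is false, already for a removable singularity in dimension three that is Levi-flat in the pointwise sense.

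The main new tool is Proposition~\ref{prop:frame}. It provides a frame and a chart such that the structure functions and the coordinates are analytic vectors, in the sense of Nelson \cite{Nelson}, for the anchor vector fields. Complex flows are then given by convergent series. Making the data analytic by solving an auxiliary equation is the idea of Malgrange's proof of the Newlander--Nirenberg theorem \cite{Malgrange}. Here analyticity is obtained only along a singular foliation. The appendix compares our results with earlier work in more detail.

\subsection{Notation}

Everything is $C^\infty$. Functions, forms, vector fields, Lie algebroids, and Dirac structures are complex unless called real. From now on $TM$ is the \emph{complexified} tangent bundle and $n=\dim M$. Repeated indices are summed in any position. Neighborhoods are shrunk without comment.

\section{Complex Dirac structures}

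\subsection{Levi-flatness}

A Dirac structure is a subbundle $L\subset TM\oplus T^*M$ that is maximally isotropic for the natural symmetric pairing and closed under
\[
 [X+\alpha,Y+\beta]=[X,Y]+\mathcal{L}_X\beta-i_Yd\alpha .
\]
It is a Lie algebroid with anchor $\rho(X+\alpha)=X$. A 2-form $B$ acts by $e^B(X+\alpha)=X+\alpha+i_XB$, and this preserves the bracket if $dB=0$.

\begin{Definition}
A Lie algebroid $A$ is \emph{Levi-flat} if the module $\cF=\rho(\Gamma(A))$ satisfies $[\cF,\overline\cF]\subset\cF+\overline\cF$.
\end{Definition}

This condition on a system of vector fields is due to H\"ormander \cite{Hormander}. It is local and invariant under gauge transformations. It holds if $A$ is the complexification of a real Lie algebroid. It also holds if $A$ is \emph{elliptic}, i.e.\ $\rho(A)+\overline{\rho(A)}=TM$, as is the case for generalized complex structures. In general the ranks of both $\rho(A)$ and $\rho(A)+\overline{\rho(A)}$ may jump.

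\subsection{The local model}

Let $Z=(Z^1,\dots,Z^q)$ be functions with $\C$-linearly independent differentials. The involutive bundle $V=\ker dZ$ is said to be \emph{integrable}. Let $\cO_Z$ be the sheaf of functions annihilated by $V$. For $h\in\cO_Z$ we can write $dh=(\partial_ah)\,dZ^a$, and $d^2h=0$ shows that $\partial_ah\in\cO_Z$.

We call a skew matrix $\Pi=(\Pi^{ab})$ a \emph{Poisson structure in $Z$} if its entries lie in $\cO_Z$ and the bracket $\{h,h'\}=\Pi^{ab}\partial_ah\,\partial_bh'$ on $\cO_Z$ satisfies the Jacobi identity. For any skew matrix of functions,
\[
 \Graph_Z(\Pi):=\{X+\xi_a\,dZ^a \mid dZ^b(X)=\xi_a\Pi^{ab}\text{ for all }b\}
\]
is a maximally isotropic subbundle. If $Z$ is a projection $S\times N\to N\subset\R^q$ and $\Pi$ is a Poisson structure in $Z$, this is $TS\times\Graph(\Pi)$.

\begin{Lemma}\label{lem:model}
$\Graph_Z(\Pi)$ is a Dirac structure if and only if $\Pi$ is a Poisson structure in $Z$. A Dirac structure $L$ with $V\subset L$ and $L\cap T_mM=V_m$ is of this form near $m$. In that case $\Pi(m)=0$ if and only if $\rho(L_m)=V_m$.
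\end{Lemma}

\begin{proof}
The bundle $\Graph_Z(\Pi)$ is spanned by $V$ and sections $H^a+dZ^a$ with $H^aZ^b=\Pi^{ab}$. For $X\in\Gamma(V)$, the bracket $[X,H^a+dZ^a]=[X,H^a]$ lies in it if and only if $X\Pi^{ab}=0$ for all $b$. Given this, $[H^a+dZ^a,H^b+dZ^b]=[H^a,H^b]+d\Pi^{ab}$ lies in it if and only if $[H^a,H^b]Z^c=\{\Pi^{ab},Z^c\}$ for all $c$. This is the Jacobi identity.

If $V\subset L$, the projection of $L$ to $T^*M$ lies in the span of the $dZ^a$. It equals this span at $m$, hence near $m$. So $L$ has sections $H^a+dZ^a$, and we put $\Pi^{ab}=H^aZ^b$. The last claim is immediate.
\end{proof}

\subsection{The guiding example}\label{sec:example}

In \eqref{eq:example} put $\alpha=dx-\ii b\,dt$ and $\beta=y^2\omega_b=y\,d\alpha-dy\wedge\alpha$. The vector field
\[
 X=\partial_t+\ii b\,\partial_x+\ii y\,b_x\,\partial_y
\]
satisfies $\alpha(X)=0$ and $i_Xd\alpha=\ii b_x\alpha$, so $i_X\beta=0$. Hence $\Graph(\omega_b)$ is spanned by
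\[
 X,\qquad y^2\partial_x+i_{\partial_x}\beta,\qquad y^2\partial_y+i_{\partial_y}\beta .
\]
At $y=0$ these sections take the independent values $X$, $dy$, $-\alpha$. By continuity they span a Dirac structure $L_b$ on $\R^3$. Its module $\cF$ is generated by $X$ and the vector fields divisible by $y^2$. The latter are preserved by brackets with $X$ and $\bar X$. If $b=b(x)$, then $[X,\bar X]=0$, so $L_b$ is Levi-flat.

\section{Analytic frames}

\subsection{Statement of the result}

Let $e_1,\dots,e_r$ be a frame of a Lie algebroid and $X_i=\rho(e_i)$. Levi-flatness is equivalent to the existence of $\C^r$-valued functions $c_{ij}$, $\gamma_{ij}$ with
\begin{equation}\label{eq:relations}
 [e_i,e_j]=c_{ij}^ke_k,\qquad
 [X_i,\bar X_j]=\gamma_{ij}^kX_k-\bar\gamma_{ji}^k\bar X_k .
\end{equation}
To get this symmetric form, average any expansion of $[X_i,\bar X_j]$ with the one given by $[X_i,\bar X_j]=-\overline{[X_j,\bar X_i]}$. Note that $\gamma$ is not determined by the frame. The indices $\alpha,\beta,\delta$ will run through $1,\dots,r,\bar1,\dots,\bar r$, with $X_{\bar\imath}=\bar X_i$.

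\begin{Proposition}\label{prop:frame}
Let $A$ be a Levi-flat Lie algebroid and $m\in M$. Near $m$, $A$ is isomorphic to a Lie algebroid over the torus $\T^n$ that has a global frame satisfying \eqref{eq:relations} and a map $f:\T^n\to\R^n$ with the following properties. The map $f$ restricts to a chart centered at $m$, and there is a constant $C$ such that every component $h$ of $c$, $\gamma$, $f$ satisfies
\begin{equation}\label{eq:analytic}
 |X_{\alpha_1}\cdots X_{\alpha_j}h|\le C^{j+1}j!
 \qquad\text{for all }j\text{ and all }\alpha_1,\dots,\alpha_j .
\end{equation}
\end{Proposition}

We first pass to the torus. Take a frame $e_i$ over a coordinate ball, viewed as a subset of $\T^n$, and a real cut-off function $\chi$ supported in the ball and equal to $1$ near $m$. The sections $\chi e_i$ satisfy \eqref{eq:relations} with the compactly supported coefficients
\[
 \chi c_{ij}^k+(X_i\chi)\delta_j^k-(X_j\chi)\delta_i^k,\qquad
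 \chi\gamma_{ij}^k-(\bar X_j\chi)\delta_i^k .
\]
With the anchors $\chi X_i$, they define a Levi-flat Lie algebroid structure on the trivial bundle over $\T^n$. Indeed, the axioms hold where $\chi\ne0$ and outside the support of $\chi$, hence everywhere by continuity. Denote its frame and coefficients by $e^0$, $c^0$, $\gamma^0$. Choose a real map $f^0$ that is a chart near $m$.

\subsection{The heat flow}

We now let the frame and the coefficients evolve as independent unknowns. The relations \eqref{eq:relations} will be recovered afterwards. The unknowns are a matrix $g$, which defines $e_i=g_i^ke^0_k$ and $X_i=\rho(e_i)$, and $u=(c,\gamma,f)$, where $c_{ij}=-c_{ji}$ and $f$ is real.

For $p=(p',p'')\in\C^r\times\C^r$ write $X(p)=p^\alpha X_\alpha$. Define the $\C^{2r}$-valued functions
\begin{gather*}
 C_{ij}=(c_{ij},0),\qquad
 C_{i\bar\jmath}=-C_{\bar\jmath i}=(\gamma_{ij},-\bar\gamma_{ji}),\qquad
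 C_{\bar\imath\bar\jmath}=(0,\bar c_{ij}),\\
 D_\alpha p=X_\alpha p+p^\beta C_{\alpha\beta},\qquad
 J_{\alpha\beta\delta}=D_\alpha C_{\beta\delta}+D_\beta C_{\delta\alpha}+D_\delta C_{\alpha\beta},\qquad
 T_{ij}=D_{\bar l}J_{li\bar\jmath}.
\end{gather*}
Thus $J$ is the formal Jacobiator. Write $X_l=Y_l+\ii Y_{r+l}$ with real vector fields $Y_\mu$, and put
\[
 \nabla h=(Y_\mu h)_{\mu=1}^{2r},\qquad \Box=Y_\mu Y_\mu,\qquad
 a_i=\bar X_lc_{li}-X_l\gamma_{il}.
\]
The flow is
\begin{equation}\label{eq:flow}
\begin{aligned}
 \dot e_i&=a_i^ke_k,\\
 \dot c_{ij}&=\bigl(X_ia_j-X_ja_i+a_i^kc_{kj}+a_j^kc_{ik}-c_{ij}^ka_k\bigr)+\bar X_lJ'_{lij},\\
 \dot\gamma_{ij}&=\bigl(-\bar X_ja_i+a_i^k\gamma_{kj}+\bar a_j^k\gamma_{ik}-\gamma_{ij}^ka_k\bigr)+T'_{ij}-\overline{T''_{ji}},\\
 \dot f&=\Box f,
\end{aligned}
\end{equation}
with initial values $e^0,c^0,\gamma^0,f^0$. The terms in parentheses are the variations caused by the change of frame. The remaining terms use the Jacobi identity to make the system parabolic along the leaves, as the Bianchi identity does for the curvature under the Yang--Mills flow.

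Let $*$ denote any real multilinear operation with constant coefficients. Then the equation for $u$ has the form
\begin{equation}\label{eq:shape}
 \dot u=\cS u+u*\nabla u+u*u*u,\qquad \cS=S^{\mu\nu}Y_\mu Y_\nu ,
\end{equation}
where the $S^{\mu\nu}$ are constant endomorphisms of the real vector space $\mathbb U$ in which $u$ takes values.

\subsection{Four lemmas}

We write $\langle\,,\rangle_\ell$ and $\|\cdot\|_\ell$ for the real inner product and the norm of the Sobolev space $H^\ell(\T^n)$, summed over all components. We use Moser's inequalities \cite[Ch.~13, \S3]{Taylor}: for $|I|\le\ell$,
\begin{align*}
 \|hh'\|_\ell&\le C\bigl(\|h\|_{C^0}\|h'\|_\ell+\|h\|_\ell\|h'\|_{C^0}\bigr),\\
 \|\partial^I(hh')-h\,\partial^Ih'\|_0&\le C\bigl(\|h\|_{C^1}\|h'\|_{\ell-1}+\|h\|_\ell\|h'\|_{C^0}\bigr).
\end{align*}

\begin{Lemma}\label{lem:garding}
There are an inner product on $\mathbb U$ and $\lambda>0$ with the following property. If $|g-1|\le\frac12$ in operator norm, then for all $\ell\ge1$ and all $h:\T^n\to\mathbb U$,
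\[
 \langle\cS h,h\rangle_\ell\le-\lambda\|\nabla h\|_\ell^2
 +C\bigl(Q_\ell(h)^2+Q_\ell(\nabla h)\|h\|_\ell\bigr).
\]
Here $Q_\ell(h)=\|h\|_\ell+\|g\|_\ell\|h\|_{C^1}$, and $C$ depends only on $\ell$, the initial data, and a bound for $\|g\|_{C^1}$.
\end{Lemma}

\begin{proof}
The second order terms of $\dot c_{ij}$ and $\dot\gamma_{ij}$ are, respectively,
\begin{gather*}
 X_i(\bar X_lc_{lj}-X_l\gamma_{jl})-X_j(\bar X_lc_{li}-X_l\gamma_{il})
 +\bar X_l(X_lc_{ij}+X_ic_{jl}+X_jc_{li}),\\
 -\bar X_j(\bar X_lc_{li}-X_l\gamma_{il})
 +\bar X_l(X_l\gamma_{ij}-X_i\gamma_{lj}+\bar X_jc_{li})
 +X_l(\bar X_l\gamma_{ij}-\bar X_j\gamma_{il}).
\end{gather*}
Up to the order of the derivatives, they equal
\[
 \Box c_{ij}-X_l(X_i\gamma_{jl}-X_j\gamma_{il}),\qquad
 \Box\gamma_{ij}+\bar X_l(X_l\gamma_{ij}-X_i\gamma_{lj}).
\]
Let $\tilde S^{\mu\nu}$ be the coefficients of this reordered operator, so that $N^{\mu\nu}=S^{\mu\nu}-\tilde S^{\mu\nu}$ is skew in $\mu,\nu$. Give $\mathbb U$ the squared norm $\kappa|c|^2+|\gamma|^2+|f|^2$. Pointwise,
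\begin{multline*}
 \langle\tilde S^{\mu\nu}Y_\nu u,Y_\mu u\rangle
 \ge\kappa|\nabla c|^2-C\kappa|\nabla c||\nabla\gamma|+|\nabla\gamma|^2+|\nabla f|^2\\
 +\tfrac12\sum_{l,i,j}|X_l\gamma_{ij}-X_i\gamma_{lj}|^2 .
\end{multline*}
For a small fixed $\kappa$ this is at least $8\lambda|\nabla u|^2$ with $\lambda>0$.

The module generated by the $Y_\mu$ does not depend on $g$ and is involutive. So $[Y_\mu,Y_\nu]$ is a combination of $Y_1,\dots,Y_{2r}$ with coefficients bounded in terms of $\|g\|_{C^1}$, whether or not $u$ satisfies \eqref{eq:relations}. Since $N^{\mu\nu}Y_\mu Y_\nu=\frac12N^{\mu\nu}[Y_\mu,Y_\nu]$, integration by parts gives $|\langle N^{\mu\nu}Y_\nu h,Y_\mu h\rangle_0|\le C\|\nabla h\|_0\|h\|_0$. Hence
\begin{equation}\label{eq:garding}
 \langle S^{\mu\nu}Y_\nu h,Y_\mu h\rangle_0\ge4\lambda\|\nabla h\|_0^2-C\|h\|_0^2 .
\end{equation}

For $|I|\le\ell$, Moser's inequalities give $\|[\partial^I,Y_\mu]h\|_0\le CQ_\ell(h)$. Commute $\partial^I$ with $Y_\mu$, integrate by parts, and commute $\partial^I$ with $Y_\nu$. This yields
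\begin{multline*}
 \langle\partial^I\cS h,\partial^Ih\rangle_0\le
 -\langle S^{\mu\nu}Y_\nu\partial^Ih,Y_\mu\partial^Ih\rangle_0\\
 +CQ_\ell(h)\bigl(\|\nabla h\|_\ell+Q_\ell(h)\bigr)+CQ_\ell(\nabla h)\|h\|_\ell .
\end{multline*}
Apply \eqref{eq:garding} to $\partial^Ih$ and use $\|\nabla\partial^Ih\|_0^2\ge\frac12\|\partial^I\nabla h\|_0^2-CQ_\ell(h)^2$. Summing over $I$ and absorbing the term $CQ_\ell(h)\|\nabla h\|_\ell$ proves the claim.
\end{proof}

\begin{Lemma}\label{lem:existence}
The system \eqref{eq:flow} has a smooth solution on $[0,t_0]\times\T^n$ with $|g-1|\le\frac12$, for some $t_0>0$.
\end{Lemma}

\begin{proof}
Write the system as $\dot U=\mathcal N(U)$ for $U=(g,u)$. For $0<\epsilon\le1$ consider $\dot U=-\epsilon\Delta^2U+\mathcal N(U)$, where $\Delta$ is the Laplacian of the torus. As $\mathcal N$ is polynomial in the derivatives of $U$ of order at most two, it is Lipschitz on bounded sets as a map $H^\ell\to H^{\ell-2}$ for $\ell>n/2+2$. The operator $e^{-t\epsilon\Delta^2}:H^{\ell-2}\to H^{\ell+1}$ has norm $O(t^{-3/4})$. Fix $\ell_0>n/2+4$. Duhamel's formula and the contraction principle give a smooth solution, which persists as long as $\|U\|_{\ell_0}$ stays bounded.

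Put $N_\ell^2=1+\|g\|_\ell^2+\|u\|_\ell^2$. Consider the maximal initial time interval on which
\begin{equation}\label{eq:bootstrap}
 N_{\ell_0}\le2N_{\ell_0}(0),\qquad |g-1|\le\tfrac12 .
\end{equation}
On it $U$ is bounded in $C^4$, hence $\dot g$ is bounded in $C^0$, uniformly in $\epsilon$. By Moser's inequalities $Q_\ell(u)\le C_\ell N_\ell$, and the quantities
\[
 Q_\ell(\nabla u),\qquad \|a_i^kg_k\|_\ell,\qquad \|u*\nabla u+u*u*u\|_\ell
\]
are at most $C_\ell(N_\ell+\|\nabla u\|_\ell)$. The term $-\epsilon\Delta^2U$ does not increase $N_\ell$. So Lemma~\ref{lem:garding} gives
\[
 \tfrac{d}{dt}N_\ell^2\le-2\lambda\|\nabla u\|_\ell^2+C_\ell N_\ell(N_\ell+\|\nabla u\|_\ell)\le C'_\ell N_\ell^2
\]
for every $\ell\ge\ell_0$, with constants independent of $\epsilon$. The case $\ell=\ell_0$ and the bound on $\dot g$ show that \eqref{eq:bootstrap} holds on an interval $[0,t_0]$ independent of $\epsilon$. On this interval every $N_\ell$ is bounded uniformly in $\epsilon$, and the equation then bounds all time derivatives. By Arzel\`a--Ascoli, a sequence of solutions with $\epsilon\to0$ converges smoothly to a solution of \eqref{eq:flow}.
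\end{proof}

\begin{Lemma}\label{lem:constraints}
This solution satisfies \eqref{eq:relations} at all times.
\end{Lemma}

\begin{proof}
We write $O(E)$ for terms bounded pointwise by a constant times $|E|$. Norms and real inner products are those of $L^2$. The adjoint of $\bar X_l$ is $-X_l$ up to a bounded function.

Let $\tilde c$ be the structure functions of the frame $e$ and $E=\tilde c-c$. Differentiating $[e_i,e_j]=\tilde c_{ij}^ke_k$ shows that $\partial_t\tilde c_{ij}$ is the parenthesis in the second line of \eqref{eq:flow}, with the same $a$ and with $\tilde c$ in place of $c$. The Jacobi identity says that $J'_{lij}$ vanishes when $c$ is replaced by $\tilde c$. Therefore
\[
 \dot E_{ij}=-\bar X_lJ'_{lij}+O(E),\qquad
 J'_{lij}=-(X_lE_{ij}+X_iE_{jl}+X_jE_{li})+O(E).
\]
The array $J'=(J'_{lij})$ is totally skew, so
\begin{align*}
 \tfrac12\tfrac d{dt}\|E\|^2
 &\le\langle J'_{lij},X_lE_{ij}\rangle+C\|E\|(\|J'\|+\|E\|)\\
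 &\le-\tfrac13\|J'\|^2+C'\|E\|(\|J'\|+\|E\|)\le C''\|E\|^2 .
\end{align*}
Since $E=0$ initially, $E=0$ at all times.

Next let $H_{ij}=[X_i,\bar X_j]-X(C_{i\bar\jmath})$, and note that $\overline{H_{ji}}=-H_{ij}$. Because $E=0$, every $\C^{2r}$-valued function $p$ satisfies
\begin{equation}\label{eq:D}
 [X_\alpha,X(p)]=X(D_\alpha p)+O(H).
\end{equation}
We have
\[
 \partial_t[X_i,\bar X_j]=-(\bar X_ja_i^k)X_k+(X_i\bar a_j^k)\bar X_k
 +a_i^k[X_k,\bar X_j]+\bar a_j^k[X_i,\bar X_k].
\]
Subtracting $\partial_tX(C_{i\bar\jmath})$ and inserting \eqref{eq:flow}, we find
\[
 \dot H_{ij}=a_i^kH_{kj}+\bar a_j^kH_{ik}-X(T_{ij})+\overline{X(T_{ji})}.
\]
Put $R_{lij}=X(J_{li\bar\jmath})$, which is skew in $l,i$. Regard vector fields as $\C^n$-valued functions on $\T^n$, on which the $X_\alpha$ act componentwise. By \eqref{eq:D} and the Jacobi identity for $X_l,X_i,\bar X_j$,
\[
 R_{lij}=-(X_lH_{ij}-X_iH_{lj})+O(H),\qquad
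 X(T_{ij})=\bar X_lR_{lij}+O(R)+O(H).
\]
The symmetry of $H$ makes the last two terms of $\dot H$ contribute equally to $\langle\dot H,H\rangle$. Hence
\begin{align*}
 \tfrac12\tfrac d{dt}\|H\|^2
 &\le2\langle R_{lij},X_lH_{ij}\rangle+C\|H\|(\|R\|+\|H\|)\\
 &\le-\|R\|^2+C'\|H\|(\|R\|+\|H\|)\le C''\|H\|^2 ,
\end{align*}
and $H=0$ as well.
\end{proof}

The last lemma is modeled on Bando's analyticity estimate for the Ricci flow \cite{Bando}.

\begin{Lemma}\label{lem:bando}
There are $t_1>0$ and $C$ such that $\|\nabla^ju(t)\|_{C^0}\le Cj!\,t^{-j}$ for all $j$ and all $0<t\le t_1$.
\end{Lemma}

\begin{proof}
Fix $\ell>n/2+1$ and write $\|\cdot\|=\|\cdot\|_\ell$. Constants may depend on the solution but not on $j$. Let $\cH=\partial_t-\cS$. Since $Q_\ell(h)\le C\|h\|$, Lemma~\ref{lem:garding} gives
\begin{equation}\label{eq:energy}
 \tfrac d{dt}\|h\|^2\le-\lambda\|\nabla h\|^2+C\|h\|^2+2\|h\|\,\|\cH h\| .
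\end{equation}
By summation this holds, with the same constants, for arrays of $\mathbb U$-valued functions such as $\nabla^ju$.

We have $\dot Y_\mu=\nabla u*\nabla$, and Lemma~\ref{lem:constraints} gives $[Y_\mu,Y_\nu]=u*\nabla$. Thus $[\cH,\nabla]h=\nabla u*\nabla h+u*\nabla^2h$. By \eqref{eq:shape},
\[
 \cH\nabla^ju=\nabla^j(u*\nabla u+u*u*u)
 +\sum_{l=0}^{j-1}\nabla^l\bigl(\nabla u*\nabla^{j-l}u+u*\nabla^{j-l+1}u\bigr).
\]
Each $*$ is one of finitely many fixed operations and leaves the remaining indices untouched, so its norm does not depend on $j$. Put $U_j=\|\nabla^ju\|$. We use the Leibniz rule, the fact that $H^\ell$ is an algebra, and the identity $\sum_{l<j}\binom li=\binom j{i+1}$ to obtain
\[
 \|\cH\nabla^ju\|\le C\sum_{i=0}^j\binom{j+1}{i+1}U_iU_{j+1-i}
 +C\sum_{i_1+i_2+i_3=j}\frac{j!}{i_1!\,i_2!\,i_3!}U_{i_1}U_{i_2}U_{i_3}.
\]
In the rest of this proof all sums are written out. Let $x_j=t^jU_j/j!$ and $y_j=t^jU_{j+1}/j!$, with $y_{-1}=0$, so that $jx_j=ty_{j-1}$. Then \eqref{eq:energy} gives
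\begin{multline*}
 \tfrac d{dt}x_j^2\le-\lambda y_j^2+2x_jy_{j-1}+Cx_j^2
 +C(j+1)x_j\sum_{i=0}^j\frac{x_i}{i+1}\,y_{j-i}\\
 +Cx_j\sum_{i_1+i_2+i_3=j}x_{i_1}x_{i_2}x_{i_3}.
\end{multline*}
Fix $j_0$ and put $\Phi=\sum_{j\le j_0}x_j^2$, $\Psi=\sum_{j\le j_0}y_j^2$, and $\Theta=\sqrt\Phi+t\sqrt\Psi$. Then
\[
 \sum_{j\le j_0}(j+1)^2x_j^2\le\Theta^2,\qquad
 \sum_{j\le j_0}\frac{x_j}{j+1}\le2\sqrt\Phi,\qquad
 \sum_{j\le j_0}x_j\le2\Theta .
\]
Young's convolution inequality now gives
\[
 \dot\Phi\le-\lambda\Psi+2\sqrt{\Phi\Psi}+C\bigl(\Phi+\Theta\sqrt{\Phi\Psi}+\Theta^2\Phi\bigr).
\]
Neither $C$ nor $\Phi(0)=\|u(0)\|^2$ depends on $j_0$. As long as $\Phi\le\Phi(0)+1$ and $t\le1$, the right hand side is at most $(-\lambda/2+C't)\Psi+C'$. Hence $\Phi\le\Phi(0)+1$ on an interval $[0,t_1]$ independent of $j_0$. The Sobolev embedding finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frame}]
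Take the solution at a time $t\in(0,t_1]$ so small that $df$ is still invertible at $m$, and subtract the constant $f(m)$ from $f$. Lemmas~\ref{lem:constraints} and~\ref{lem:bando} give \eqref{eq:relations} and \eqref{eq:analytic}.
\end{proof}

\subsection{Complex flows}

Fix data as in Proposition~\ref{prop:frame}. Call $\zeta\in\C^{2r}$ \emph{real} if $\zeta=(v,\bar v)$. In that case $X(\zeta)$ is a real vector field, and we denote its time one flow by $\varphi_\zeta$. For arbitrary small $\zeta\in\C^{2r}$ and $w\in\C^r$ put
\[
 F(x,\zeta)=\sum_{j\ge0}\frac1{j!}\bigl(X(\zeta)^jf\bigr)(x),\qquad s(x,w)=F\bigl(x,(w,0)\bigr).
\]

\begin{Proposition}\label{prop:flows}
The following hold for small $\zeta$, $\eta$, $w$.
\begin{itemize}
\item[(i)] $F$ is smooth, and holomorphic in $\zeta$.
\item[(ii)] There are sections $\tilde e_i(x,w)$ of $A$, smooth and holomorphic in $w$, with $\tilde e_i(x,0)=e_i(x)$ and
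\begin{equation}\label{eq:MC}
 \partial_{w^i}s=\rho(\tilde e_i)s,\qquad
 \partial_{w^i}\tilde e_j-\partial_{w^j}\tilde e_i=[\tilde e_i,\tilde e_j].
\end{equation}
\item[(iii)] There is a smooth map $\Lambda(x,\zeta,\eta)=\zeta+\eta+O(|\zeta|^2+|\eta|^2)$ with values in $\C^{2r}$ such that $F(\varphi_\zeta(x),\eta)=F(x,\Lambda(x,\zeta,\eta))$ whenever $\zeta$ is real.
\end{itemize}
\end{Proposition}

\begin{proof}
(i) Let $h$ satisfy \eqref{eq:analytic} and put $\hat h=e^{X(\zeta)}h$. Use linear coordinates on $\C^{2r}$ in which the real vectors form $\R^{2r}$. The series $\hat h$ converges uniformly on $\T^n\times P$ for some polydisc $P$ about $0$. So its Fourier coefficients $\hat h_k(\zeta)$, $k\in\mathbb Z^n$, are holomorphic and uniformly bounded on $P$.

For real $\zeta$, Taylor's formula and \eqref{eq:analytic} give $\hat h=h\circ\varphi_\zeta$, which is smooth. Hence $|\hat h_k|\le C_N(1+|k|)^{-N}$ on the real points of $P$, for every $N$. By the two-constants theorem, applied in one variable at a time, there is $\theta>0$ with the following property: a holomorphic function bounded by $1$ on $P$ and by $\epsilon\le1$ on its real points is bounded by $\epsilon^\theta$ on $\frac12P$. Thus $|\hat h_k|\le C_N'(1+|k|)^{-\theta N}$ on $\frac12P$ for every $N$, and $\hat h$ is smooth there. This applies to $F=\hat f$ and to the functions $\hat C_{\alpha\beta}^\delta$.

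(ii) Identities between objects holomorphic in $\zeta$ can be checked on formal power series in $\zeta$. Let the $\C^{2r}$-valued functions $G_\alpha(x,\zeta,\tau)$, $0\le\tau\le1$, solve the linear differential equation
\[
 \partial_\tau G_\alpha=\zeta^\beta\,\hat C_{\beta\alpha}^\delta(x,\tau\zeta)\,G_\delta,
\]
with the matrix $G=(G_\alpha^\beta)$ equal to the identity at $\tau=0$. They are smooth, and holomorphic in $\zeta$. By the Leibniz rule the formal series $e^{\tau\ad X(\zeta)}X_\alpha$ satisfy the same equation, so they equal $X(G_\alpha)$. For $\zeta=(w,0)$ we get in the same way $G_i''=0$ and $e^{\tau\ad(w^je_j)}e_i=G_i^ke_k$. Put
\[
 \tilde G=\int_0^1G\,d\tau,\qquad \tilde e_i(x,w)=\tilde G_i^k\bigl(x,(w,0)\bigr)e_k .
\]
Duhamel's formula for the derivative of an exponential gives
\begin{equation}\label{eq:duhamel}
 \partial_{\zeta^\alpha}e^{X(\zeta)}=X(\tilde G_\alpha)\,e^{X(\zeta)},\qquad
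 \partial_{w^i}\exp(w^je_j)=\tilde e_i\exp(w^je_j).
\end{equation}
The second identity holds for formal series over the enveloping algebra of $\Gamma(A)$. The first identity implies the first equation of \eqref{eq:MC}. Equality of mixed derivatives in the second implies the other.

(iii) Consider the holomorphic vector fields $\xi_\alpha=(G|_{\tau=1}\,\tilde G^{-1})_\alpha^\beta\,\partial_{\zeta^\beta}$ near $0\in\C^{2r}$. They depend smoothly on $x$ and equal $\partial_{\zeta^\alpha}$ at $0$. By \eqref{eq:duhamel}, every smooth $h$ satisfies, as formal series,
\[
 \xi_\alpha\hat h=X(G_\alpha|_{\tau=1})\,e^{X(\zeta)}h=e^{X(\zeta)}X_\alpha h=\widehat{X_\alpha h}.
\]
Therefore $(\xi_{\alpha_1}\cdots\xi_{\alpha_j}F)(x,0)=(X_{\alpha_1}\cdots X_{\alpha_j}f)(x)$. For constant $\zeta,\eta$, let $\Lambda(x,\zeta,\eta)$ be the point reached from $0$ by following first $\zeta^\alpha\xi_\alpha$ and then $\eta^\alpha\xi_\alpha$ for unit time. Taylor expansion gives
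\[
 F\bigl(x,\Lambda(x,\zeta,\eta)\bigr)=\sum_{j,l}\frac1{j!\,l!}\bigl(X(\zeta)^jX(\eta)^lf\bigr)(x).
\]
For real $\zeta$ this series equals $F(\varphi_\zeta(x),\eta)$, by Taylor's formula and \eqref{eq:analytic}.
\end{proof}

\section{The splitting theorem}

\subsection{Statement of the theorems}

\begin{Theorem}[Splitting theorem]\label{thm:splitting}
Let $L$ be a Levi-flat complex Dirac structure and $m\in M$. Near $m$ there are functions $Z^1,\dots,Z^q$ with independent differentials, a Poisson structure $\Pi$ in $Z$, and a closed 2-form $B$ such that
\[
 L=e^B\Graph_Z(\Pi).
\]
Either one of the following can be arranged:
\begin{itemize}
\item[(a)] $B$ vanishes at $m$, and $q=n-\dim(L\cap T_mM)$;
\item[(b)] $\Pi$ vanishes at $m$, and $q=n-\dim\rho(L_m)$.
\end{itemize}
\end{Theorem}

We say that $L$ \emph{splits as a product} at $m$ if (b) holds with $Z=(z,y)$ for some chart $(x,z,y)\in\R^d\times\C^k\times\R^l$. Then $\Pi$ is independent of $x$ and holomorphic in $z$. So
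\[
 L=e^B\bigl(T\R^d\times\Graph_{(z,y)}(\Pi)\bigr),
\]
where the second factor lives on an open subset of $\C^k\times\R^l$. We call a Lie algebroid $A$ \emph{clean} at $m$ if every real vector in $\rho(A_m)$ is the value of a real vector field in $\rho(\Gamma(A))$.

\begin{Theorem}\label{thm:product}
An arbitrary complex Dirac structure $L$ splits as a product at $m$ if and only if it contains, near $m$, a Levi-flat Lie subalgebroid $A$ that is clean at $m$ and satisfies $\rho(A_m)=\rho(L_m)$. A Levi-flat $L$ splits as a product at $m$ if and only if it is clean at $m$.
\end{Theorem}

Both theorems rest on the following result for Lie algebroids, which we prove first.

\begin{Theorem}\label{thm:algebroid}
Let $A$ be a Levi-flat Lie algebroid and $K\subset A_m$ a subspace on which $\rho$ is injective. Then every basis of $K$ extends to commuting local sections $\epsilon_1,\dots,\epsilon_p$ of $A$ whose anchors span an integrable bundle $V=\ker dZ$.
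\end{Theorem}

\begin{proof}
Proposition~\ref{prop:frame} is unaffected by a constant change of frame, so we may assume that the given basis is $e_1(m),\dots,e_p(m)$. Renumber the components of $f$ so that $(X_if^j)_{i,j\le p}$ is invertible at $m$. By \eqref{eq:MC} and the implicit function theorem, there is a smooth map $x\mapsto w(x)\in\C^p\times\{0\}\subset\C^r$ with $w(m)=0$ and $s^j(x,w(x))=0$ for $j\le p$. Put
\begin{equation}\label{eq:sigma}
 \sigma(x)=(x,w(x)),\qquad Z^a=s^{p+a}\circ\sigma,\qquad \epsilon_i=\tilde e_i\circ\sigma\quad(i\le p).
\end{equation}
Let $d_Ms$ be the differential of $s$ in $x$, which is invertible near $(m,0)$. For $v\in TM$, \eqref{eq:MC} and the holomorphy of $s$ in $w$ give
\[
 d(s\circ\sigma)(v)=d_Ms\bigl(v+dw^i(v)\rho(\epsilon_i)\bigr).
\]
So $v\in\ker dZ$ if and only if $v=-dw^i(v)\rho(\epsilon_i)$. Since $Z$ has $n-p$ components, $\ker dZ$ has dimension at least $p$. It follows that the $dZ^a$ are independent, that the $\rho(\epsilon_i)$ form a frame of $\ker dZ$, and that $dw^j(\rho(\epsilon_i))=-\delta_i^j$. By the chain rule and \eqref{eq:MC},
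\[
 [\epsilon_i,\epsilon_j]=\bigl([\tilde e_i,\tilde e_j]-\partial_{w^i}\tilde e_j+\partial_{w^j}\tilde e_i\bigr)\circ\sigma=0.\qedhere
\]
\end{proof}

\subsection{Two lemmas on gauge transformations}

For an involutive subbundle $W\subset T\Sigma$, let $d_W$ be the differential on sections of $\wedge^\bullet W^*$. Solvability results of the following kind have been obtained by $L^2$ methods \cite{Hormander,JYY}. We deduce the one we need from Theorem~\ref{thm:algebroid}.

\begin{Lemma}\label{lem:poincare}
If $W$ is Levi-flat, then every $d_W$-closed form $\eta$ of degree $1$ or $2$ is locally $d_W$-exact.
\end{Lemma}

\begin{proof}
In degree $2$, the bracket
\[
 [(X,h),(X',h')]=\bigl([X,X'],\,Xh'-X'h+\eta(X,X')\bigr)
\]
makes $W\oplus\C$ a Levi-flat Lie algebroid. By Theorem~\ref{thm:algebroid} it has commuting sections whose anchors $X_i$ form a frame of $W$. Write them as $(X_i,\theta(X_i))$ with $\theta\in\Gamma(W^*)$. That they commute gives $d_W\theta+\eta=0$.

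In degree $1$, let $W'$ be the bundle on $\Sigma\times\C$ spanned by $\partial_{\bar z}$ and the vectors $X+\eta(X)\partial_z$ for $X\in W$. It is involutive and Levi-flat, hence locally integrable by Theorem~\ref{thm:algebroid}. Since $\partial_z\notin W'$, it annihilates near $(m,0)$ a function $Z$ with $\partial_zZ\ne0$. Solve $Z(x,h(x))=Z(m,0)$ for $h$. Differentiating along $X\in W$ and comparing with $XZ+\eta(X)\partial_zZ=0$ gives $Xh=\eta(X)$.
\end{proof}

The next lemma is a complex counterpart of the construction of dual pairs from sprays in real Dirac geometry \cite{FM}.

\begin{Lemma}\label{lem:gauge}
Let $A$ be a Levi-flat Lie subalgebroid of a Dirac structure $L$, with $s$ and $\tilde e_i$ as in Proposition~\ref{prop:flows}. Let $\sigma(x)=(x,w(x))$ for any smooth map $w$ with $w(m)=0$. Then there is a closed 2-form $B$ near $m$ such that
\[
 v+i_vB=-dw^i(v)\,\tilde e_i\circ\sigma\in L\qquad\text{for all }v\in\ker d(s\circ\sigma).
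\]
\end{Lemma}

\begin{proof}
We work near $(m,0)$ in $\Sigma=M\times\C^r$. By \eqref{eq:MC}, the sections $\partial_{w^i}-\tilde e_i$ and $\partial_{\bar w^i}$ of the Dirac structure $L\times T\C^r$ commute. They span an isotropic involutive bundle $\cW$ on which the anchor is injective. Its image $W$ annihilates $s$, so $W=\ker ds$ by a dimension count. The module $\Gamma(W)+\overline{\Gamma(W)}$ is generated by $\partial_{w^i}$, $\partial_{\bar w^i}$, $X_i$, $\bar X_i$. Hence $W$ is Levi-flat.

By isotropy, $\cW=e^{\Omega_0}W$ for some 2-form $\Omega_0$. Involutivity means that $i_{X'}i_Xd\Omega_0=0$ for $X,X'\in W$. In particular $\Omega_0|_W$ is $d_W$-closed. By Lemma~\ref{lem:poincare} there are 1-forms $\theta$ and $\eta_j$ with
\[
 \Omega_0=d\theta+\eta_j\wedge ds^j .
\]
Now $0=i_{X'}i_Xd\Omega_0=d\eta_j(X,X')\,ds^j$, so each $\eta_j|_W$ is $d_W$-closed and thus equals $d_Wh_j$ for a function $h_j$. The closed form $\Omega=d\theta+dh_j\wedge ds^j$ has the same contractions with $W$ as $\Omega_0$. Therefore $\cW=e^\Omega W$.

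Put $B=\sigma^*\Omega$. If $v\in\ker d(s\circ\sigma)$, then $\sigma_*v\in W$. Its lift to $\cW$ is
\[
 \sigma_*v+i_{\sigma_*v}\Omega=dw^i(v)(\partial_{w^i}-\tilde e_i)+d\bar w^i(v)\,\partial_{\bar w^i}.
\]
Projecting the vector part to $M$ and pulling back the form part by $\sigma$ gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:splitting}}

Let $K\subset L_m$ be a subspace on which $\rho$ is injective. Take $\sigma$, $Z$, $\epsilon_i$ from \eqref{eq:sigma} with $A=L$, and let $V=\ker dZ$. Lemma~\ref{lem:gauge} gives a closed $B$ with $e^B\rho(\epsilon_i)=\epsilon_i$. Thus $V\subset L':=e^{-B}L$ and $e^BV_m=K$.

For (a), take $K=L\cap T_mM$. Then $V_m=K$ and $i_vB=0$ for $v\in V_m$. So at $m$ we have $B=b_{ab}\,dZ^a\wedge dZ^b$ for some constants $b_{ab}$. Subtracting this closed form from $B$ does not change $e^BV$ and achieves $B_m=0$. Then $L'\cap T_mM=V_m$, and Lemma~\ref{lem:model} applies to $L'$.

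For (b), take $K$ complementary to $\ker\rho$ in $L_m$. Then
\[
 V_m\subset L'\cap T_mM\subset\rho(L'_m)=V_m,
\]
and Lemma~\ref{lem:model} applies with $\Pi(m)=0$.\qed

\subsection{Proof of Theorem~\ref{thm:product}}

Suppose that $L$ splits as a product. Then $V$ is spanned by the $\partial_{x^j}$ and $\partial_{\bar z^j}$, and $V_m=\rho(L_m)$. So $A=e^BV$ has the required properties, and $L$ itself is clean at $m$. It remains to show that the existence of $A$ implies a product splitting. The last assertion then follows by taking $A=L$. We use induction on the dimension $d$ of the space of real vectors in $\rho(L_m)$.

For $d>0$ we follow the inductive step of \cite{Blohmann}. By cleanness, $A$ has a section $X+\alpha$ with $X$ real and $X_m\ne0$. Choose a chart centered at $m$ in which $X=\partial_x$, and let $\theta$ be the coefficientwise primitive of $\alpha$ in $x$ that vanishes at $x=0$. Since $\alpha(X)=0$, we have $i_Xd\theta=\alpha$. So $X$ is a section of both $e^{-d\theta}A$ and $e^{-d\theta}L$. These bundles are therefore invariant under the flow of $X$, and by isotropy their covectors annihilate $X$. Hence they equal $T\R\times A'$ and $T\R\times L'$, for a Dirac structure $L'$ on $\{x=0\}$ and a subalgebroid $A'\subset L'$. Restricting vector fields to $x=0$ and dropping their $\partial_x$-components shows that $A'$ is Levi-flat and clean at $m$, with $\rho(A'_m)=\rho(L'_m)$. The induction hypothesis applies to $L'$.

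Now let $d=0$. Apply Propositions~\ref{prop:frame} and~\ref{prop:flows} to $A$, and number the frame so that $X_1,\dots,X_k$ give a basis of $\rho(L_m)$. Since $d=0$, these vectors and their conjugates are linearly independent. Choose a submanifold $N\ni m$ whose tangent space is complementary to their span. For $y\in N$ and small $z\in\C^k\times\{0\}\subset\C^r$ consider the equation
\[
 \Lambda\bigl(y,(v,\bar v),(w,0)\bigr)=(0,z)
\]
for $v,w\in\C^r$. Its linearization is $(v+w,\bar v)=(0,z)$, which is uniquely solvable. So it has a smooth solution $v(z,y)$, $w(z,y)$ that vanishes at $z=0$, with $v=\bar z+O(|z|^2)$.

The map $\psi(z,y)=\varphi_{(v,\bar v)}(y)$ has the differential $(z,Y)\mapsto\bar z^iX_i+z^i\bar X_i+Y$ at $(0,m)$. Hence $(z,y)$ is a chart of $M$, and $\partial_{\bar z^i}=X_i$ at $m$. In this chart put $\sigma=(\psi,w)$. By Proposition~\ref{prop:flows}(iii),
\[
 s\circ\sigma=F\bigl(y,(0,z)\bigr),
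\]
which is holomorphic in $z$. So the bundle $V=\ker d(z,y)$, spanned by the $\partial_{\bar z^i}$, lies in $\ker d(s\circ\sigma)$. Lemma~\ref{lem:gauge} gives a closed $B$ with $V\subset e^{-B}L$. Since $V_m=\rho(L_m)$, Lemma~\ref{lem:model} finishes the proof.\qed

\subsection{Corollaries of the splitting theorem}

A real Dirac structure is Levi-flat and clean. For it the preceding proof stays real and ends with $k=0$, which returns \eqref{eq:Blohmann} with $\Pi(m)=0$.

\begin{Corollary}\label{cor:constant}
Suppose that $\rho(L)+\overline{\rho(L)}$ is an involutive subbundle of corank $l$. Then near every point $L$ is a gauge transform of the product of $T\R^d$ with a smooth $l$-parameter family of holomorphic Poisson structures on an open subset of $\C^k$, vanishing at the point. In particular, an elliptic Dirac structure is locally a gauge transform of the product of a tangent bundle and a holomorphic Poisson structure.
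\end{Corollary}

\begin{proof}
$L$ is Levi-flat. The real bundle map $\operatorname{Im}\rho$ has constant rank, so its kernel is a subbundle and $L$ is clean. Apply Theorem~\ref{thm:product}. The bundle $V+\bar V=\ker dy$ is contained in $\rho(L)+\overline{\rho(L)}$, with equality at $m$ and hence near $m$. So $dy$ annihilates $\rho(L)$, which means that all brackets with the functions $y^j$ vanish.
\end{proof}

\begin{Example}
Let $b=b(x)$ vanish at $0$ but on no neighborhood of $0$. Theorem~\ref{thm:splitting} applies to the Dirac structure $L_b$ of Section~\ref{sec:example}. However, $L_b$ is not clean at the origin. Indeed, $X=\partial_t$ there, while on $y=0$ every element of $\cF$ is a multiple of $\partial_t+\ii b\,\partial_x$, and a nonzero multiple can be real only where $b=0$. So $L_b$ does not split as a product, and general complex-valued functions $Z$ are needed in Theorem~\ref{thm:splitting}.
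\end{Example}

\section{Splitting of complex presymplectic forms with singularities}

\subsection{Removable singularities}

Let $M_{\mathrm{sing}}\subset M$ be closed and nowhere dense, and let $\omega$ be a closed complex 2-form on its complement. Following \cite{Blohmann}, a singularity at $m$ is \emph{removable} if $\Graph(\omega)$ extends to a Dirac structure $L$ near $m$. The extension is unique.

\begin{Theorem}\label{thm:omega}
If the singularity of $\omega$ at $m$ is removed by a Levi-flat Dirac structure $L$, then near $m$
\begin{equation}\label{eq:omega}
 \omega=\omega_{\mathrm{reg}}+\tfrac12(\Pi^{-1})_{ab}\,dZ^a\wedge dZ^b .
\end{equation}
Here $\omega_{\mathrm{reg}}$ is smooth and closed, and $\Pi$ is a Poisson structure in $Z$ that vanishes at $m$ and is invertible off $M_{\mathrm{sing}}$. Conversely, the singularities of every form \eqref{eq:omega} are removable.

If $L$ is elliptic at $m$, then $Z$ can be chosen to be a submersion to $\C^q$, along which $\omega-\omega_{\mathrm{reg}}$ is the pull-back of a meromorphic 2-form. The points to which $\omega$ does not extend then form the preimage of a complex hypersurface.
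\end{Theorem}

\begin{proof}
The anchor of $e^B\Graph_Z(\Pi)$ is surjective exactly where $\Pi$ is invertible. There the bundle is the graph of $B+\frac12(\Pi^{-1})_{ab}\,dZ^a\wedge dZ^b$. So the first claim follows from Theorem~\ref{thm:splitting}(b), and the converse from Lemma~\ref{lem:model}. Ellipticity is an open condition, so in the elliptic case Corollary~\ref{cor:constant} applies with $l=0$. The hypersurface is $\{\det\Pi=0\}$.
\end{proof}

\subsection{A removable singularity that does not split}

Call $L$ \emph{pointwise Levi-flat} if $[X,\bar X']_x\in\rho(L_x)+\overline{\rho(L_x)}$ for all $X,X'\in\cF$ and all $x\in M$. The following proposition transplants Nirenberg's construction of a vector field without first integrals \cite{Nirenberg73} to the guiding example.

\begin{Proposition}\label{prop:counter}
There is a smooth real function $b(t,x)$ such that $L_b$ is pointwise Levi-flat, but is not of the form $e^B\Graph_Z(\Pi)$ on any neighborhood of the origin. In particular, the removable singularity of $\omega_b$ at the origin has no splitting \eqref{eq:omega}.
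\end{Proposition}

\begin{proof}
Let $D_k$ be the closed disc of radius $2^{-k-2}$ about $(t,x)=(2^{-k},0)$. Choose a smooth $h\ge0$ that is positive exactly on the interiors of these disjoint discs, and put $b=t^3(1+h)$.

Off $y=0$ the anchor of $L_b$ is surjective. On $y=0$ the only bracket to be checked is $[X,\bar X]=-2\ii b_t\,\partial_x$. It vanishes if $t=0$. If $t\ne0$, then $b\ne0$ and it lies in the span of $X$ and $\bar X$. So $L_b$ is pointwise Levi-flat.

Suppose that $L_b=e^B\Graph_Z(\Pi)$. The anchor has rank $3-q+\rk\Pi$, which equals $1$ on $y=0$. Since $\rk\Pi$ is even, $q=2$ and $\Pi=0$ on $y=0$. So $\ker dZ$ is spanned by $X$ on $y=0$, and $X=\partial_t$ at the origin. Hence one component of $Z$ restricts on $y=0$ to a function $\phi(t,x)$ with
\[
 \partial_x\phi(0,0)\ne0,\qquad P\phi=-\ii t^3h\,\partial_x\phi,\qquad\text{where }P=\partial_t+\ii t^3\partial_x .
\]
For $t>0$ the function $\phi_-(t,x)=\phi(t,x)-\phi(-t,x)$ also satisfies $P\phi_-=-\ii t^3h\,\partial_x\phi$. Outside the discs it is therefore a holomorphic function of $x-\ii t^4/4$, and it vanishes on $t=0$. By Schwarz reflection and the identity theorem, it vanishes outside the discs near the origin. Stokes' theorem now gives
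\[
 \int_{D_k}t^3h\,\partial_x\phi\;dt\,dx=0
\]
for all large $k$. This contradicts $\partial_x\phi(0,0)\ne0$.
\end{proof}

\appendix

\section{Relation to earlier splitting theorems}

For real Dirac structures Theorem~\ref{thm:splitting} adds nothing to \cite{Blohmann}. The normal form of \cite{BLM} holds along a whole transversal. Our results concern a neighborhood of a point, and we do not prove a complex version along large transversals.

The theorem of Aguero and Rubio \cite[Thm.~7.1]{AR} assumes that $L\cap\bar L$ and $\rho(L)+\overline{\rho(L)}$ have constant rank. It extends the theorem of Abouzaid and Boyarchenko \cite{AB} for generalized complex structures. Aguero has related results for complex Lie algebroids and complex Poisson bivectors, also under constant rank assumptions \cite{Aguero24,Aguero25}. These theorems do not require Levi-flatness, but they split off only real directions. Theorems~\ref{thm:splitting} and~\ref{thm:algebroid} need no constant ranks and also treat the complex directions. The latter is what reduces the transverse factor to a Poisson structure vanishing at the point.

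The elliptic case of Corollary~\ref{cor:constant} is essentially due to Bailey \cite{Bailey}. For generalized complex structures his result is finer than ours in one respect: his gauge transformation is real. Our proof is independent of his and uses no Nash--Moser iteration.

For $A=K$ an involutive subbundle of $TM$, Theorem~\ref{thm:algebroid} is a complex Frobenius theorem. When $A+\bar A$ has constant rank, it is due to Nirenberg \cite{Nirenberg57}. Systems without this assumption were studied by H\"ormander \cite{Hormander} and by Ji, Yao, and Yu \cite{JYY}. For complex $b$-manifolds, Barron and Francis \cite{BF} obtained a full normal form. In these cases the bundle to be integrated is given, and the equations for $Z$ are linear. When the rank of the anchor jumps, the bundle $V$ is itself unknown and has to be found together with $Z$ and $B$.

\end{document}
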